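\documentclass[aps,pra,twocolumn,floatfix]{revtex4-2}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}
\def\ii{{\rm i}}
\newcommand{\dd}{{\rm d}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bn}{{\bf n}}
\newcommand{\bh}{{\bf h}}
\newcommand{\bS}{{\bf S}}
\newcommand{\bsig}{\boldsymbol{\sigma}}

\begin{document}

\title{Non-Gaussian Limit Law of Magnetization Transfer in an Isotropic Integrable Spin Chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Simulations of isotropic integrable spin chains indicate that the magnetization transferred in time $t$ is of order $t^{1/3}$ and almost, but not quite, Gaussian. Here we prove that the deviation survives at infinite time, for the integrable space-time discretization of the Landau--Lifshitz magnet at infinite temperature. The rescaled transfer converges, with all moments and at an algebraic rate, to a distribution that does not depend on the time step. Its tails are stretched relative to a Gaussian, with exponent $3/2$. The cumulant generating function is of order $t|\lambda|^3$ at small counting field $\lambda$, which establishes a dynamical critical point at $\lambda=0$. No hydrodynamic assumption is made.
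\end{abstract}

\maketitle

{\bf Introduction}---A dynamical universality class is usually recognized by an exponent and a two-point scaling function. The full counting statistics of a conserved charge is a finer probe, and isotropic integrable spin chains show how much finer it can be. Their spin correlations spread as $t^{2/3}$, with a profile close to that of the Kardar--Parisi--Zhang (KPZ) class \cite{KPZ,Ljubotina19,KP20}, a behavior attributed to giant quasiparticles \cite{GV19,DGIV20}. The transferred magnetization, however, is symmetrically distributed and cannot follow the skewed KPZ law \cite{KIP22}.

Krajnik, Schmidt, Ilievski and Prosen \cite{KSIP} simulated a discretized Landau--Lifshitz magnet for $2^{20}$ time steps. At the isotropic point they found that the cumulants of order $n=2,4,6$ grow as $t^{n/3}$, with an excess kurtosis of only about $0.02$. They left open whether the limit is truly non-Gaussian or is a Gaussian approached very slowly, for instance logarithmically. They also asked for the structure of the large deviations. Experiments and simulations of quantum chains \cite{Rosenberg24,Valli25} reach much shorter times.

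The easy-axis distribution observed in Ref.~\cite{KSIP} has since been derived from hydrodynamics \cite{YKBI} and, in related quantum models, microscopically \cite{Fujimoto}. At the isotropic point, the available theories of the distribution are effective ones: two coupled KPZ modes \cite{DGV23}, and a soliton gas with an adjustable cutoff, which gives model-dependent tails \cite{KUD}. Rigorous progress concerns the two-point function of the quantum chain. Takasan \cite{Takasan} proved that its second spatial moment is $t^{4/3+o(1)}$. Related results, including the exact $t^{4/3}$ growth, are reported in Refs.~\cite{manuscripts}, which we know only through his account. To our knowledge, a non-Gaussian limit law has not been established in any isotropic chain.

In this work, we settle the question for the isotropic model simulated in Ref.~\cite{KSIP}. We prove that:
(i) the typical distribution exists, is independent of the time step, and is approached algebraically, which excludes logarithmic corrections;
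(ii) it is non-Gaussian, with tail exponent $3/2$;
(iii) the same exponent governs the tails up to the ballistic scale, producing a cubic singularity in the counting field.

{\bf Model}---We consider an infinite chain of unit vectors $\bS_\ell\in\mathcal S^2$, initially independent and uniformly distributed. In one time step, the map
\begin{equation}\label{gate}
\begin{split}
\bS_1'&=\frac{\sigma^2\bS_1+\tau^2\bS_2+\tau\,\bS_1\times\bS_2}{\sigma^2+\tau^2},\\
\bS_2'&=\bS_1+\bS_2-\bS_1',
\end{split}
\end{equation}
with $\sigma^2=(1+\bS_1\cdot\bS_2)/2$, acts first on all even bonds and then on all odd bonds \cite{KP20}. Up to the normalization of $\tau>0$, this is the isotropic case of the discretization \cite{LLMM} used in Ref.~\cite{KSIP}. The cumulative current $J(t)$ is the sum of $S_1^3-S_1'^3$ over the first $t$ gates on a fixed bond. It is symmetric by rotational invariance, and $|J(t)|\le2t$.

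{\bf Anomalous statistics of magnetization transfer}---Let $G(\lambda|t)=\langle e^{\lambda J(t)}\rangle$ and let $c_n(t)$ be the cumulants of $J(t)$. We write $\|Y\|_p=\langle|Y|^p\rangle^{1/p}$. The Wasserstein distance $W_p(Y,Y')$ is the infimum of $\|Y-Y'\|_p$ over all couplings. Fix $0<\epsilon<1/48$. Positive constants $c,C$ may depend on $\tau$ and $\epsilon$, but never on $t$ or $p$, and $A\asymp B$ means $cB\le A\le CB$.

\emph{Theorem.} There is a symmetric random variable $\chi$, whose law does not depend on $\tau$, such that for all integers $t\ge1$ and all real $p\ge1$
\begin{gather}
W_p\big((\tau t)^{-1/3}J(t),\,\chi\big)\le C\,p^{2/3}(p/t)^{\epsilon},\label{conv}\\
\|\chi\|_p\asymp p^{2/3}.\label{moments}
\end{gather}

A Gaussian variable has $\|\cdot\|_p\asymp p^{1/2}$, so $\chi$ is not Gaussian. If $\kappa_n$ are its cumulants, Eq.~\eqref{conv} gives, for each $n$,
\begin{equation}\label{cumulants}
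c_n(t)=\kappa_n\,(\tau t)^{n/3}+O(t^{n/3-\epsilon}),
\end{equation}
and $\kappa_2>0$ by Eq.~\eqref{moments}. We deduce the theorem from two propositions, both proved in the Supplemental Material.

{\bf Methods}---We embed the circuit in a lattice of commuting flows. To each \emph{label} $w=\alpha+\ii s$ with $s>0$ we assign a lattice direction $e_w$. An edge in this direction carries a unit vector $\bn$, or equivalently the matrix $q=\alpha-\ii s\,\bn\cdot\bsig$. The two routes around a plaquette are related by
\begin{equation}\label{flat}
(1+\zeta q_1)(1+\zeta q_2)=(1+\zeta q_2')(1+\zeta q_1')
\end{equation}
for all $\zeta=x+\ii y$, where $q_k$ and $q_k'$ have the same label. There is a translation-invariant random solution in which \emph{the vectors along every increasing path are independent and uniform} (Sec.~S1). The height $\bh$ is defined by $\bh(0)=0$ and $\bh(u+e_w)-\bh(u)=s\bn$.

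The circuit \eqref{gate} is the plane with labels $\pm\tau+\ii$. With the notation $[t,w]=t(e_w-e_{-\bar w})$, we have
\begin{equation}\label{embedding}
h^3\big([t,r(\tau+\ii)]\big)\overset{\rm law}{=}r\,J(t)\qquad\text{for all }r>0.
\end{equation}
Circuits with different resolutions $r$ and different time steps thus live on one probability space.

Let $T_{uv}(\zeta)$ be the ordered product of the matrices $1+\zeta q$, normalized to unit determinant, along any path from $u$ to $v$, with inverses for backward steps. We always keep $|\zeta w|\le1/4$. The function
\begin{equation}
d_\zeta(u,v)=\log\|T_{uv}(\zeta)\|
\end{equation}
is a pseudometric on the lattice. It is subharmonic in $\zeta$ and vanishes for real $\zeta$, where $T_{uv}$ is unitary. Expanding $T_{uv}$ to first order gives
\begin{equation}\label{derivative}
|\bh(v)-\bh(u)|=\lim_{y\downarrow0}d_{\ii y}(u,v)/y.
\end{equation}

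Up to errors of order one, $d_\zeta$ is a distance on a line. More precisely, $d_\zeta(u,v)\approx|H_\zeta(v)-H_\zeta(u)|$ for a scalar function $H_\zeta$ with independent increments along increasing paths (Sec.~S2). The mean increment in direction $e_w$ is an explicit Lyapunov exponent $\gamma_w$. For $v=\sum_wv_we_w$ we put $\gamma_v=\sum_wv_w\gamma_w$. Then
\begin{align}
\gamma_w&=\tfrac23s^2y^2\big[1-4\alpha x+O(|\zeta w|^2)\big],\label{gw}\\
\gamma_{[t,w]}&=-\tfrac{16}{3}\,t\alpha s^2\,xy^2+O\big(t|w|^5|\zeta|^3y^2\big).\label{gt}
\end{align}

Several ingredients are borrowed. Refactorization is the standard source of Yang--Baxter maps \cite{Veselov}. Independence along paths is the analogue of the Burke property of stationary growth models \cite{BCS}, and subharmonicity is a classical tool for Lyapunov exponents \cite{CraigSimon}. The function $H_\zeta$ plays the role of the coordinate in which solitons move freely \cite{DSY,Aggarwal}. Commuting flows with large auxiliary spins also appear in Refs.~\cite{Takasan,manuscripts}, where they serve to average the current. We use them instead to compare two circuits through a maximum principle in $\zeta$.

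{\bf Typical distribution}---The first proposition says that a displacement whose exponent $\gamma_v$ has no cubic term transports much less than $t^{1/3}$. Put $\theta=1/3-\epsilon>5/16$.

\emph{Proposition 1.} Let $v$ have labels in a fixed compact subset of the upper half-plane. Suppose that $\sum_w|v_w|\le C_0N$ and that
\begin{equation}\label{hyp}
|\gamma_v(\zeta)|\le C_0\,(1+N|\zeta|^3)\,y^2
\end{equation}
in a fixed neighborhood of $\zeta=0$. There are $\rho_0$ and $C$, independent of $v$ and $N$, such that for $p\ge1$, $\rho=N/p\ge\rho_0$ and $|\zeta|\le\frac12\rho^{-1/8}$,
\begin{equation}\label{prop1}
\|d_\zeta(0,v)\|_p\le Cp\,\big(\rho^{\theta}|y|+\rho^{2\theta}y^2\big).
\end{equation}
In particular, $\|\bh(v)\|_p\le Cp\rho^\theta$ by Eq.~\eqref{derivative} and Fatou's lemma.

To prove Eq.~\eqref{conv}, take two time steps $\tau,\tau'$ and two times $t\le t'\le2t$, and set
\begin{equation}
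w=\frac{\tau+\ii}{\tau^{1/3}},\qquad w'=\Big(\frac{t}{\tau't'}\Big)^{1/3}(\tau'+\ii).
\end{equation}
Then $t\alpha s^2=t'\alpha's'^2=t$, so the cubic terms in Eq.~\eqref{gt} cancel and $v=[t,w]-[t',w']$ satisfies Eq.~\eqref{hyp} with $N=t$. Proposition 1, translation invariance and Eq.~\eqref{embedding} give
\begin{equation}\label{cauchy}
W_p\bigg(\frac{J_\tau(t)}{(\tau t)^{1/3}},\frac{J_{\tau'}(t')}{(\tau't')^{1/3}}\bigg)\le Cp^{2/3}\Big(\frac pt\Big)^{\epsilon}.
\end{equation}
For $t<\rho_0p$ the same bound follows from $|J(t)|\le2t$.

The right-hand side is summable over successive doublings of $t$. Taking $\tau'=\tau$ and using completeness of $W_p$, we obtain a limit $\chi$ and Eq.~\eqref{conv}. Taking $t'=t$ shows that the limit is the same for all $\tau$. Finally, Eq.~\eqref{conv} at $t=\lceil p\rceil$, together with $|J(t)|\le2t$, gives the upper bound in Eq.~\eqref{moments}.

The comparison also applies to several space-time points at once. The vertex $[\lfloor bt\rfloor,w]+m(e_w+e_{-\bar w})$, with $m=\lfloor\xi(\tau t)^{2/3}\rfloor$, lies $2m$ sites away from the original bond. Relative to its primed counterpart, the additional terms in $\gamma_v$ are $O(1+N^{2/3}|\zeta|^2)y^2$, which Eq.~\eqref{hyp} allows. Hence all finite-dimensional distributions of the height converge under KPZ scaling, to a $\tau$-independent limit.

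{\bf Tails}---The lower bound in Eq.~\eqref{moments} follows from the next statement, which in particular shows that $\chi$ is not identically zero.

\emph{Proposition 2.} $\liminf_{p\to\infty}p^{-2/3}\|\chi\|_p>0$.

The idea of the proof is to magnetize a segment weakly, at an entropy cost of order $p$. If the proposition failed, the magnetization would stay in the segment. This would use up the entire entropy deficit and leave the surroundings in equilibrium. But a magnetized segment also lacks large solitons, and that deficit necessarily travels outward.

Equations \eqref{conv} and \eqref{moments} imply $\|J(t)\|_p\asymp p^{2/3}t^{1/3}$ for $1\le p\le ct$, and the upper bound holds for all $p$. The Markov and Paley--Zygmund inequalities give
\begin{align*}
\PP\big(|J(t)|>e\|J(t)\|_p\big)&\le e^{-p},\\
\PP\big(|J(t)|>\tfrac12\|J(t)\|_p\big)&\ge\frac14\bigg(\frac{\|J(t)\|_p}{\|J(t)\|_{2p}}\bigg)^{2p}\ge e^{-Cp}.
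\end{align*}
Choosing $p$ to be a suitable multiple of $J^{3/2}t^{-1/2}$ in each, we find
\begin{equation}\label{tails}
-\log\PP\big(|J(t)|>J\big)\asymp\frac{J^{3/2}}{t^{1/2}},\quad Ct^{1/3}\le J\le ct.
\end{equation}
The upper bound on the probability persists for $J>ct$. In the same way, $-\log\PP(|\chi|>j)\asymp j^{3/2}$ for large $j$.

{\bf Dynamical criticality}---Integrating the upper tail bound against $e^{\lambda J}$ bounds $G$ from above. Retaining only the event $J(t)>c'\lambda^2t$, for $\lambda>0$ and a small constant $c'$, bounds it from below. The result is
\begin{equation}\label{scgf}
\log G(\lambda|t)\asymp t|\lambda|^3,\qquad Ct^{-1/3}\le|\lambda|\le c.
\end{equation}
Every limit point of $t^{-1}\log G(\lambda|t)$ is therefore of order $|\lambda|^3$ near the origin, and cannot be analytic there.

Likewise, $\log\langle e^{\lambda\chi}\rangle$ is even, real analytic and of order $|\lambda|^3$ at infinity, so it is not a polynomial. Infinitely many $\kappa_{2n}$ are thus nonzero. By Eq.~\eqref{cumulants}, no cumulant grows faster than the threshold power $t^{n/3}$, while the variance and infinitely many higher cumulants attain it.

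{\bf Conclusion and discussion}---We have proved that magnetization transfer in the isotropic Landau--Lifshitz circuit has a non-Gaussian limit law. Slow relaxation to a Gaussian, one of the two scenarios proposed in Ref.~\cite{KSIP}, is ruled out for this model. At late times the time step enters only through the product $\tau t$, so the limiting standardized cumulants are the same throughout the family. The exponent $3/2$ is that of the heavier tail of the stationary KPZ distribution \cite{BaikRains}, although here it appears on both sides.

Several questions remain. We have no formula for the law of $\chi$, and our argument does not say which higher cumulants are nonzero. In particular, it does not determine the kurtosis. We do not expect the rate $1/48$ to be optimal, and our constants are not uniform in the continuous-time limit $\tau\to0$. The easy-axis regime, higher-rank models and quantum chains are not covered. Whether the Heisenberg chain has the same limit $\chi$ is now a precise question.

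\clearpage
\onecolumngrid
\setcounter{equation}{0}
\renewcommand{\theequation}{S\arabic{equation}}
\begin{center}
\textbf{\large Supplemental Material for\\ ``Non-Gaussian Limit Law of Magnetization Transfer in an Isotropic Integrable Spin Chain''}
\end{center}

\section*{S1. Lattice of commuting flows}

\subsection*{Exchange of two factors}
Let $q_1,q_2$ have distinct labels, and put ${\bf M}=s_1\bn_1+s_2\bn_2$ and
\begin{equation}\label{swap}
V=q_1^\dagger-q_2=\alpha_1-\alpha_2+\ii\,{\bf M}\cdot\bsig,\qquad q_k'=V^{-1}q_kV.
\end{equation}
The matrix $V$ is a multiple of a unitary, with $\det V\ge|w_1-w_2|^2>0$. It commutes with $q_1+q_2$, so $q_1'+q_2'=q_1+q_2$. Since $q_1q_1^\dagger=q_1^\dagger q_1$ is a scalar, $q_2q_1V=Vq_1q_2$, so $q_2'q_1'=q_1q_2$. This proves Eq.~\eqref{flat}.

The exchange \eqref{swap} rotates the pair $(\bn_1,\bn_2)$ rigidly about ${\bf M}$, by an angle that depends only on ${\bf M}$. It therefore preserves the uniform measure on $\mathcal S^2\times\mathcal S^2$. For $w_1=\tau+\ii$ and $w_2=-\tau+\ii$ we have $|{\bf M}|^2=4\sigma^2$, and expanding Eq.~\eqref{swap} gives
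\begin{equation}
\bn_2'=\frac{\sigma^2\bn_1+\tau^2\bn_2+\tau\,\bn_1\times\bn_2}{\sigma^2+\tau^2}.
\end{equation}
As $q_2'$ is the new left factor, this is the gate \eqref{gate}.

\subsection*{The stationary field}
Take a box in the lattice generated by finitely many labels, with bottom corner $o_-$ and top corner $o_+$. Put independent uniform vectors on one increasing path from $o_-$ to $o_+$, and let $P(\zeta)$ be the ordered product of the factors $1+\zeta q$. Any other such path is reached by exchanging adjacent steps with distinct labels. Each exchange preserves $P$ and the product uniform measure.

The outcome does not depend on the sequence of exchanges. Indeed, $P(-1/w)\ne0$ almost surely for every label $w$, because it is a polynomial in the vectors that is nonzero when they all coincide. If the last factor has label $w$, its kernel at $\zeta=-1/w$ is the eigenspace $\bn\cdot\bsig=-1$, and this must be the kernel of $P(-1/w)$. Thus $P$ determines the last factor. The remaining product inherits the nonvanishing property, and induction shows that each ordering of the labels admits only one factorization.

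Two paths that share an edge are connected by exchanges not involving that edge, so every edge receives a well-defined vector. Restricting to a smaller box reproduces the construction in that box. We thus obtain a translation-invariant field on the whole lattice. By Eq.~\eqref{flat}, both $T_{uv}$ and $\bh$ are independent of the path.

A time slice of the circuit is a staircase with alternating labels $\tau+\ii$ and $-\tau+\ii$. A gate moves the vertex between two spins by $-[1,\tau+\ii]$ and lowers its height by the transferred spin. Translation invariance then gives Eq.~\eqref{embedding} for $r=1$. Multiplying all labels by $r$ leaves the action of Eq.~\eqref{swap} on the vectors unchanged. It multiplies $\bh$ by $r$ and replaces $T(\zeta)$ by $T(r\zeta)$, which gives the general case.

\section*{S2. Estimates at a fixed spectral parameter}

The normalized edge matrix is
\begin{equation}
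L=e^{l\,\bn\cdot\bsig},\qquad l=\frac12\log\frac{1+\zeta\bar w}{1+\zeta w},\qquad
a={\rm Re}\,l=\frac12\,{\rm artanh}\frac{2sy}{1+2\alpha x+|\zeta w|^2}.
\end{equation}
Choose a box containing all vertices under consideration. Let $\phi_\pm\in\mathbb C^2$ be uniform unit vectors, independent of each other and of the field, and the same for all $\zeta$. Define
\begin{equation}
\psi_\pm(u)=T_{uo_\pm}(\zeta)\phi_\pm,\qquad H_\zeta(u)=-\log\|\psi_+(u)\|,\qquad
\omega_\zeta(u)=-\log\big|\det\big(\hat\psi_+(u),\hat\psi_-(u)\big)\big|,
\end{equation}
where hats denote normalization. Note that $\psi_\pm(u)=T_{uv}\psi_\pm(v)$. We often omit the subscript $\zeta$.

\subsection*{Independent increments}
If ${\bf m}$ is the Bloch vector of $\psi_+(u+e_w)$, then
\begin{equation}\label{increment}
H(u+e_w)-H(u)=\tfrac12\log\big(\cosh2a+\bn\cdot{\bf m}\,\sinh2a\big).
\end{equation}
Read an increasing path backward from $o_+$. At each step $\bn\cdot{\bf m}$ is uniform on $[-1,1]$, whatever was read before. The increments are therefore independent and bounded by $|a|\le Cs|y|$. Their mean is
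\begin{equation}
\gamma_w=a\coth2a-\tfrac12=\tfrac23a^2+O(a^4).
\end{equation}
The ratio $\gamma_w/(sy)^2$ is analytic in $\alpha x$, $(sy)^2$ and $|\zeta w|^2$. Its expansion gives Eq.~\eqref{gw}, and its part odd in $\alpha x$ gives Eq.~\eqref{gt}.

Join $u$ and $u+v$ to their coordinatewise minimum by increasing paths, and apply Hoeffding's inequality to each. With $\Sigma^2=y^2\sum_w|v_w|s_w^2$, we get for all $K>0$
\begin{equation}\label{hoeffding}
\PP\big(|H(u+v)-H(u)-\gamma_v|>C\Sigma\sqrt K\big)\le4e^{-2K},\qquad
\|H(u+v)-H(u)-\gamma_v\|_p\le C\Sigma\sqrt p.
\end{equation}

\subsection*{Distances}
The spinors $\psi_\pm(u)$ depend on the two halves of an increasing path through $u$, so they are independent. Their directions are uniform by rotational invariance. Hence $e^{-2\omega(u)}$ is uniform on $[0,1]$, that is,
\begin{equation}\label{angle}
\PP\big(\omega(u)>K\big)=e^{-2K}.
\end{equation}
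Given independence, this only requires \emph{one} of the two directions to be uniform.

Since $\det T=1$, the determinant of $(\psi_+,\psi_-)$ is the same at all vertices. Thus $\log\|\psi_-\|=H+\omega+{\rm const}$. A unit vector has coefficients of modulus at most $e^{\omega(v)}$ in the basis $\hat\psi_\pm(v)$. Applying $T_{uv}$ to this expansion gives
$\|T_{uv}\|\le e^{\omega(v)+H(v)-H(u)}+e^{\omega(u)+H(u)-H(v)}$.
Using also $\|T_{uv}\|=\|T_{vu}\|$, we obtain for any two vertices
\begin{equation}\label{line}
|H(v)-H(u)|\le d_\zeta(u,v)\le|H(v)-H(u)|+\omega(u)+\omega(v)+\log2.
\end{equation}

\subsection*{Small changes of the spectral parameter}
Suppose that the labels lie in a fixed compact set and that increasing paths in the box have at most $CN$ steps. We claim that
\begin{equation}\label{continuity}
\PP\big(|H_{\zeta'}(u)-H_\zeta(u)|>K\big)\le Ce^{-2K}\qquad\text{if }|\zeta'-\zeta|\le N^{-2}.
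\end{equation}
Let $\psi,\psi'$ denote $\psi_+$ at $\zeta,\zeta'$. Write $\psi'/\|\psi\|=A\hat\psi+B\hat\psi^\perp$ and $Q=|A|^2+N|B|^2$, so that $Q=1$ at $o_+$. Applying the same matrix $L=L(\zeta)$ to both spinors gives
\begin{equation}
A\mapsto A+bB,\qquad |B|\mapsto\frac{|B|}{\|L\hat\psi\|^{2}},\qquad b=\frac{(L\hat\psi)^\dagger L\hat\psi^\perp}{\|L\hat\psi\|^2}.
\end{equation}
The variable $b$ is bounded. It has mean zero, because rotating $\bn$ about ${\bf m}$ rotates its phase. Moreover,
\begin{equation}
\big\langle\|L\hat\psi\|^{-4}\big\rangle=\frac12\int_{-1}^1\frac{\dd k}{(\cosh2a+k\sinh2a)^{2}}=1.
\end{equation}
The conditional mean of $Q$ therefore grows by a factor at most $1+C/N$. To complete the step, apply $L(\zeta')L(\zeta)^{-1}=1+O(N^{-2})$ to $\psi'$. This multiplies $Q$ by at most $1+CN^{-3/2}$. After $CN$ steps we still have $\langle Q\rangle\le C$. Since $\|\psi'\|^2/\|\psi\|^2\le Q$, Markov's inequality and the exchange $\zeta\leftrightarrow\zeta'$ prove Eq.~\eqref{continuity}.

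\section*{S3. Proof of Proposition 1}

Take $\rho=N/p$ sufficiently large and set
\begin{equation}
\delta=\rho^{-1/8},\qquad R=\delta\log\rho,\qquad K=10p\log\rho,\qquad X=\lceil p\rho^{5/8}\log^4\rho\rceil\le N.
\end{equation}
Let $u=Xe_\ii$, and use the smallest box containing $0$, $v$ and $\pm u$. We will show that $H(v)$ lies between $H(-u)$ and $H(u)$, up to an error $O(K)$, at every fixed $|\zeta_0|<\delta$. Define
\begin{equation}
E(\zeta)=H_\zeta(v)-H_\zeta(u),\qquad f(\zeta)=d_\zeta(u,v).
\end{equation}
The function $f$ is subharmonic, and $|E|\le f\le CN$.

\subsection*{The sign away from the real axis}
Let $|x|\le2R$ and $\delta\le|y|\le2\delta$. Since $1+NR^3=o(X)$ as $\rho\to\infty$, Eqs.~\eqref{hyp} and \eqref{gw} give $\langle E\rangle\le-cXy^2$. The deviation allowed by Eq.~\eqref{hoeffding} is $C|y|\sqrt{NK}$, which is $o(Xy^2)$ because $\sqrt{NK}=o(X\delta)$. Hence
\begin{equation}\label{sign}
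\PP\big(E(\zeta)>0\big)\le4e^{-2K}.
\end{equation}

\subsection*{Maximum principle}
Let $Z_k$ be a planar random walk started at $\zeta_0$, independent of the field and of $\phi_\pm$. Its steps are uniform on the circle of radius $N^{-2}$. Let $k_*$ be its exit time from the rectangle $|x|<R$, $|y|<\delta$. The martingale $({\rm Im}\,Z_k)^2-k/(2N^4)$ shows that $\langle k_*\rangle\le CN^4$. The harmonic function $\cosh(x/\delta)\cos(y/\delta)$ stays positive up to time $k_*$. Optional stopping applied to it shows that the probability of a \emph{lateral} exit, meaning $|{\rm Im}\,Z_{k_*}|<\delta$, is at most $Ce^{-R/\delta}=C/\rho$.

Let $\mathcal B$ be the event that at least one of the following occurs:
\begin{enumerate}
\item[(a)] $\omega_{Z_k}(u)>K$ or $\omega_{Z_k}(v)>K$ for some $k\le k_*$;
\item[(b)] $|E(Z_{k+1})-E(Z_k)|>2K$ for some $k<k_*$;
\item[(c)] the exit is not lateral and $E(Z_{k_*})>0$.
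\end{enumerate}
Condition on the walk and use Eqs.~\eqref{angle}, \eqref{continuity} and \eqref{sign}. A union bound gives $\PP(\mathcal B)\le CN^4e^{-2K}$. Let $\PP_Z$ denote probability over the walk alone. By Markov's inequality, $\PP_Z(\mathcal B)\le1/N$ outside a set of configurations of probability $CN^5e^{-2K}$.

Fix a configuration outside this set, and suppose that $E(\zeta_0)>2K$. Stop the walk when $E(Z_k)\le2K$ for the first time, or at $k_*$, whichever comes first. Outside $\mathcal B$ there are two possibilities at the stopping point. If $E\le2K$, then $E>0$ by (b), and so $f\le5K$ by (a) and Eq.~\eqref{line}. Otherwise the exit is lateral, by (c). Since $f(Z_k)$ is a bounded submartingale under $\PP_Z$,
\begin{equation}
E(\zeta_0)\le f(\zeta_0)\le5K+CN\big[\PP_Z(\mathcal B)+C/\rho\big]\le CK.
\end{equation}
The same argument applies to $H(-u)-H(v)$, with $f=d_\zeta(-u,v)$. Thus
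\begin{equation}
H(-u)-CK\le H(v)\le H(u)+CK
\end{equation}
at $\zeta_0$, except with probability $CN^5e^{-2K}$.

\subsection*{Moments}
By Eq.~\eqref{hoeffding}, $|H(\pm u)-H(0)|\le C(Xy^2+K)$ except with probability $Ce^{-2K}$. Together with Eqs.~\eqref{angle} and \eqref{line}, this gives $d_\zeta(0,v)\le C(K+Xy^2)$ for each $|\zeta|<\delta$, except with probability $CN^5e^{-2K}\le C\rho^{-10p}$. Here we used $N^5=p^5\rho^5\le\rho^{10p}$. Since $d_\zeta(0,v)\le CN$ always,
\begin{equation}\label{almost}
\|d_\zeta(0,v)\|_p\le Cp\log^4\!\rho\;\big(1+y^2/r^2\big),\qquad r=\rho^{-5/16}.
\end{equation}

It remains to replace the constant term by $|y|/r$ for $|\zeta|\le\delta/2$. This is immediate if $|y|\ge r/2$. For $0<y<r/2$, compare $d_\zeta$ with its harmonic majorant in the upper half-disc of radius $r$ centered at $x$. As $d_\zeta$ vanishes on the diameter, the Poisson formula gives
\begin{equation}
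d_{x+\ii y}(0,v)\le\frac{Cy}{r}\int_0^\pi d_{x+re^{\ii\varphi}}(0,v)\,\dd\varphi.
\end{equation}
Apply Minkowski's inequality and Eq.~\eqref{almost} on the arc. The case $y<0$ is identical. Since $\theta>5/16$, the logarithms can be absorbed, and Eq.~\eqref{prop1} follows.\hfill$\square$

\section*{S4. Proof of Proposition 2}

Suppose, to the contrary, that $\|\chi\|_p=o(p^{2/3})$ along a sequence $p\to\infty$. All limits below are taken along this sequence. We may set $\tau=1$. Define
\begin{equation}
v_n=\big[n,(p/n)^{1/3}(1+\ii)\big],\qquad t=\lceil p^2\rceil,\qquad v=v_t,\qquad r=(p/t)^{1/3}\to0,\qquad u_\xi=\lfloor\xi p/r^2\rfloor\,e_{\ii r}.
\end{equation}
By Eqs.~\eqref{embedding} and \eqref{conv}, the assumption implies
\begin{equation}\label{frozen}
\|h^3(v)\|_p=o(p).
\end{equation}
The spectral parameter will range over the open unit disc $U$ centered at $A(-1+\ii)$, where $A$ is a large constant. The box defining $H$ contains the $v_n$ used below, and $u_\xi$ and $v+u_\xi$ for $-p\le\xi\le1$. Norms $\|\cdot\|_p$ always refer to the equilibrium measure $\PP$.

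\subsection*{The increment of $H$ in time}
Let $n_0=\lceil A^6p\rceil$. For $n_0\le n\le n'\le2n$, put $\rho=n/p$. Apply Proposition 1 to $v_n-v_{n'}$, after multiplying the labels by $\rho^{1/3}$ and $\zeta$ by $\rho^{-1/3}$. Its condition $|\zeta|\le\frac12\rho^{5/24}$ holds on $U$ for large $A$, and we get
\begin{equation}
\|d_\zeta(v_n,v_{n'})\|_p\le CpA^2\rho^{-\epsilon}.
\end{equation}
Summing over doublings from $n_0$ to $t$ gives $\|H(v)-H(v_{n_0})\|_p\le CpA^2$.

For $v_{n_0}$ itself, Eq.~\eqref{gt} gives $\gamma_{v_{n_0}}=-\frac{16}3pxy^2+O(pA)$, and Eq.~\eqref{hoeffding} applies with $\Sigma^2\le CpA^4$. Therefore
\begin{equation}\label{flux}
D_p(\zeta)=\frac{H_\zeta(v)-H_\zeta(0)}{p}\qquad\text{satisfies}\qquad\big\|D_p+\tfrac{16}3xy^2\big\|_p\le CA^2\quad\text{on }U,
\end{equation}
with $C$ independent of $A$.

\subsection*{Two tilted measures}
Define probability measures by
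\begin{equation}
\dd\mu\propto e^{h^3(u_1)-h^3(u_0)}\,\dd\PP,\qquad \dd\mu'\propto e^{h^3(v+u_1)-h^3(v+u_0)}\,\dd\PP.
\end{equation}
Their normalizations agree by translation invariance. Under $\mu$, the vectors on an increasing path through $u_0$ and $u_1$ remain independent. Those between $u_0$ and $u_1$ have density proportional to $e^{rn^3}$, and the others are uniform. The same holds under $\mu'$ for the translated segment.

Since $1\le(\sinh k)/k\le e^{k^2/6}$, we have $\langle(\dd\mu/\dd\PP)^2\rangle\le e^p$. The Cauchy--Schwarz and Markov inequalities then give, for any $Y$ and any $k>0$,
\begin{equation}\label{transfer}
\mu\big(|Y|>k\|Y\|_p\big)\le(e/k)^{p/2}.
\end{equation}
By Eqs.~\eqref{flux} and \eqref{transfer}, we can fix $A$ so large that
\begin{equation}\label{range}
\mu\big(4A^3\le D_p(\zeta)\le7A^3\big)\to1\qquad\text{for each }\zeta\in U.
\end{equation}

The logarithm of $\dd\mu/\dd\mu'$ is the difference of two translates of $h^3(v)$. By Eqs.~\eqref{frozen} and \eqref{transfer}, it is $o(p)$ in $\mu$-probability. Consequently,
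\begin{equation}\label{contiguity}
\mu'(\mathcal E_p)\le e^{-cp}\quad\Longrightarrow\quad\mu(\mathcal E_p)\to0
\end{equation}
for any events $\mathcal E_p$. This is the only use of the assumption.

Fix $\xi\ge0$. Under $\mu'$, the segment from $v+u_{-\xi}$ to $v$ is untilted. Its increments \eqref{increment} are therefore independent with their equilibrium law, and Hoeffding's inequality applies. The direction of $\psi_-(v+u_{-\xi})$ is uniform, so Eq.~\eqref{angle} holds at that vertex. In both cases, deviations of order $p$ have exponentially small probability. By Eq.~\eqref{contiguity}, the following hold in $\mu$-probability:
\begin{equation}\label{final}
H(v)-H(v+u_{-\xi})=\tfrac23p\,\xi y^2+o(p),\qquad\omega(v+u_{-\xi})=o(p).
\end{equation}
Equation \eqref{angle} also holds under $\mu$ at $u_0$ and at $u_1$, because $\psi_-(u_0)$ and $\psi_+(u_1)$ have uniform directions.

\subsection*{The increment of $H$ across the magnetized segment}
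We claim that, in $\mu$-probability,
\begin{equation}\label{slab}
H(u_1)-H(u_0)=p\,g(\zeta)+o(p),\qquad g=\tfrac13\big(y^2-x^2+y\coth\beta\big),\qquad\beta=y/|\zeta|^2.
\end{equation}
On this segment $l=r(y-\ii x)+O(r^3)$. Reading backward from $u_1$, one step changes the Bloch vector of $\psi_+$ by
\begin{equation}
2r\big[y\,(\bn-(\bn\cdot{\bf m}){\bf m})+x\,\bn\times{\bf m}\big]+O(r^2).
\end{equation}
For uniform $\bn$ this step is isotropic about ${\bf m}$, with mean square $\frac83r^2|\zeta|^2+O(r^3)$. The tilt multiplies the density of $\bn$ by $1+rn^3+O(r^2)$. Write $m=m^3$. For a smooth function $\Phi$ on $[-1,1]$, the conditional mean change of $\Phi(m)$ is then
\begin{equation}\label{generator}
\tfrac23r^2\Big[|\zeta|^2\big((1-m^2)\Phi'\big)'+y(1-m^2)\Phi'\Big]+O(r^3)
=\tfrac23r^2|\zeta|^2e^{-\beta m}\big(e^{\beta m}(1-m^2)\Phi'\big)'+O(r^3).
\end{equation}
By Eq.~\eqref{increment}, the conditional mean change of $\log\|\psi_+\|$ is $r^2(\frac23y^2+\frac13ym)+O(r^3)$.

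Let $\bar m=\coth\beta-1/\beta$ be the mean of $m$ under the weight $e^{\beta m}$, and choose
\begin{equation}
\Phi'(m)=\frac{\beta\,e^{-\beta m}}{2(1-m^2)}\int_{-1}^m(k-\bar m)\,e^{\beta k}\,\dd k.
\end{equation}
This is smooth, since the integral vanishes at $m=\pm1$. With this choice, Eq.~\eqref{generator} equals $\frac13r^2y(m-\bar m)+O(r^3)$. The increments of $\log\|\psi_+\|-\Phi(m)$ are thus $O(r)$, with conditional mean $r^2g+O(r^3)$, where $g=\frac23y^2+\frac13y\bar m$. Over $\lfloor p/r^2\rfloor$ steps, the martingale part has variance $O(p)$ and the accumulated error is $O(pr)$. This proves Eq.~\eqref{slab}.

Note that $0<g\le A^2$ on $U$. The function $\beta={\rm Im}(-1/\zeta)$ is harmonic, with $|\nabla\beta|=|\zeta|^{-2}$ and $\partial_y\beta=(x^2-y^2)/|\zeta|^4$. Direct differentiation, with $\Delta=\partial_x^2+\partial_y^2$, gives
\begin{equation}\label{deficit}
\Delta g=\frac{\beta^2}{\sinh^2\beta}\,\frac{2g}{y^2}<\frac{2g}{y^2}.
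\end{equation}

\subsection*{Passing to the limit}
Let $\xi\ge0$ be rational and $\eta\in\{0,1\}$. By Eqs.~\eqref{line}, \eqref{final} and \eqref{slab},
\begin{equation}\label{approx}
p^{-1}d_\zeta(u_\eta,\,v+u_{-\xi})-\big|D_p-\eta g-\tfrac23\xi y^2\big|\to0
\end{equation}
in $\mu$-probability for each $\zeta\in U$. By Eq.~\eqref{range}, the distance from $D_p$ to $[4A^3,7A^3]$ also tends to zero.

Each of these quantities has a norm $\|\cdot\|_p$ that is bounded uniformly in $p$ and $\zeta\in U$, by Eqs.~\eqref{hoeffding}--\eqref{line} and \eqref{flux}. Equation \eqref{transfer} makes them uniformly integrable under $\mu$. Their $L^1(U)$ norms therefore tend to zero in $\mu$-mean. Since there are only countably many of them, we can select one configuration for each $p$ such that they all tend to zero in $L^1(U)$.

We now use a standard compactness theorem: a sequence of nonnegative subharmonic functions that is bounded in $L^1(U)$ has a subsequence converging in $L^1_{\rm loc}(U)$ \cite{Hormander}. Applied to Eq.~\eqref{approx} with $\xi=\eta=0$, it shows that $D_p\to D$ along a subsequence, with $4A^3\le D\le7A^3$. Nonnegativity of the Laplacian survives $L^1_{\rm loc}$ limits. Hence both $F=D$ and $F=D-g$ are bounded functions, bounded below by a positive constant, that satisfy
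\begin{equation}\label{family}
\Delta\,|F-\xi y^2|\ge0\qquad\text{for all }\xi\ge0
\end{equation}
in the sense of distributions. Here we have rescaled $\xi$ and extended to real values by continuity.

\subsection*{The contradiction}
Taking $\xi=0$ in Eq.~\eqref{family} gives $\Delta F\ge0$, and taking $\xi$ large gives $\Delta F\le2\xi$. So $\Delta F$ is a bounded function, and $F$ has a continuous version.

Fix $\zeta_0=x_0+\ii y_0\in U$ and put $\xi_0=F(\zeta_0)/y_0^2>0$. If $0\le\xi_-<\xi_0<\xi_+$, then $\xi_-y^2<F<\xi_+y^2$ near $\zeta_0$. In that neighborhood Eq.~\eqref{family} gives $2\xi_-\le\Delta F\le2\xi_+$. As $\zeta_0$ and $\xi_\pm$ are arbitrary,
\begin{equation}
\Delta F=2F/y^2\qquad\text{almost everywhere on }U.
\end{equation}
Subtracting the equations for $F=D$ and $F=D-g$ yields $\Delta g=2g/y^2$, which contradicts Eq.~\eqref{deficit}.\hfill$\square$

\end{document}
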